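\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,enumerate}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{crl}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{df}[theorem]{Definition}
\newtheorem{assumption}[theorem]{Assumption}
\newtheorem{rmk}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\Hi}{\mathcal{H}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\iu}{\mathrm{i}}
\newcommand{\eu}{\mathrm{e}}
\newcommand{\di}{\mathrm{d}}
\newcommand{\fv}{f_{\mathrm{var}}}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\supp}{supp}

\title[Corner entanglement in graphene]{Eigenvalue intersections and the corner term in the entanglement entropy of graphene}
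\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that the entanglement entropy of a large polygon, in the ground state of a two-dimensional tight-binding semimetal, consists of a perimeter term and a universal logarithmic corner term. Such a term was predicted for Dirac fermions by Casini, Huerta and Leitao. Its coefficient is a sum over the corners and over the band intersections, and each summand depends only on the corner and on the scale-invariant model of the eigenspaces at the intersection. The expansion holds for the von Neumann entropy and for all R\'enyi entropies of index larger than $1/2$. For the von Neumann entropy, the coefficient is strictly negative if the Fermi projector is discontinuous, and zero otherwise. In monolayer and rhombohedral multilayer graphene it is determined by the angles of the polygon and by the eigenspace vorticity.

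\medskip
\noindent\textsc{Keywords}: entanglement entropy, corner term, Szeg\H{o} asymptotics, Dirac points, eigenspace vorticity, graphene.
\end{abstract}

\maketitle
\tableofcontents

\section*{Introduction}

The growth of the entanglement entropy with the size of a region is one of the standard probes of a quantum ground state. In two dimensions the leading term is usually proportional to the length of the boundary, with a coefficient that depends on all microscopic details. At a critical point the next term is expected to be universal: each corner of a polygon of size $L$ should contribute a multiple of $\log L$, fixed by its angle and by the low-energy theory \cite{FM,CH}. For massless Dirac fermions this term was computed with field-theoretic methods by H.~Casini, M.~Huerta and L.~Leitao \cite{CHL}. It has since been related to the central charge \cite{BMW} and tested numerically on the lattice \cite{Hel}. To our knowledge it has not been proved in any lattice model with Dirac points, for the von Neumann entropy or for any R\'enyi entropy.

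For free fermions, the entropy of a region is the trace of a function of the Fermi projector compressed to that region, so the problem is one of Szeg\H{o} asymptotics. Two situations are well understood. If the symbol jumps across a Fermi surface, the leading term is of order $L\log L$. This was recognised by D.~Gioev and I.~Klich \cite{GK}, and proved by H.~Leschke, A.~Sobolev and W.~Spitzer \cite{LSS} on the basis of \cite{So}. If the symbol and the test function are regular, corners contribute only constants \cite{Die,Pf}.

A semimetal lies in between, since its symbol is discontinuous at isolated points. For regularised continuum Dirac operators, area laws were obtained in \cite{BM,FLS}. The result closest to ours is due to L.~Bollmann \cite{Bo}, who treats a regularised massless Dirac projector on cubes of $\R^d$. For analytic test functions he obtains an expansion with an error $O(\log L)$, and he identifies the logarithmic term for polynomials of degree at most three. The quadratic case, which describes charge fluctuations, is also known from explicit computations \cite{HLM,ESW}.

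In this paper we obtain the logarithmic term for the entropies themselves. Let $\Omega$ be a lattice polygon, with corners $W_v$, and let the bands touch at the points $K_1,\dots,K_M$. We prove that
\[
S(L\Omega)=\mathrm{const}\cdot L+\Big(\sum_{v}\sum_{j=1}^M b(W_v;P_j)\Big)\log L+o(\log L),
\]
where $P_j$ is the scale-invariant model of the Fermi projector at $K_j$, and $b$ is defined in terms of this model alone (Theorem \ref{Th:main}). In particular, different intersection points do not interfere. For the von Neumann entropy the coefficient of $\log L$ is strictly negative, for every polygon, as soon as one of the $P_j$ is not constant (Theorem \ref{Th:sign}).

The starting point is an idea of D.~Monaco and G.~Panati \cite{MP}. To determine the decay of Wannier functions in graphene, they replace the eigenprojectors near an intersection by a homogeneous \emph{canonical model}, labelled by the \emph{eigenspace vorticity}, and show that this model produces a tail of order $|x|^{-2}$. This power is scale invariant in two dimensions, so every dyadic distance from a corner should contribute the same amount to the entropy. However, the entropy is not linear in the projector, the function defining it is not smooth, and each of these contributions is hidden under a much larger perimeter term. We therefore compare regions that agree locally. Section \ref{sec:local} shows that the difference of their entropy densities is bounded uniformly in the scale. It uses Schatten quasi-norms to handle non-smooth functions, as is done in \cite{LSS}. Section \ref{sec:universality} shows that this difference sees only the models $P_j$ at large scales. Section \ref{sec:entropy} sums over the scales and determines the sign.

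Our results are two-dimensional and do not cover R\'enyi indices $\alpha\le1/2$. We do not show that the remainder is bounded, nor do we derive the differential equations by which the corner function is evaluated in \cite{CHL}.

\section{Basic concepts}

\subsection{Fermi projectors with point singularities}

Let $\Gamma\subset\R^2$ be a lattice whose unit cell has area $1$, let $\T^*=\R^2/\Gamma^*$ be the Brillouin torus, and let $\Hi=\ell^2(\Gamma;\C^N)$. A bounded matrix-valued function $P(k)$ on $\T^*$ defines an operator $P$ on $\Hi$, with kernel
\[
\check P(x-y)=\frac1{(2\pi)^2}\int_{\T^*}\eu^{\iu k\cdot(x-y)}P(k)\,\di k .
\]
The following hypothesis is in force throughout the paper.

\begin{assumption}\label{Ass}
The matrices $P(k)$ are orthogonal projectors, and depend smoothly on $k\in\T^*\setminus\{K_1,\dots,K_M\}$. For each $j$:
\begin{enumerate}[(i)]
\item $\|\partial^\nu P(K_j+q)\|\le C_\nu|q|^{-|\nu|}$ for all multi-indices $\nu$ and all small $q\ne0$;
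\item the limit $P_j(q):=\lim_{t\downarrow0}P(K_j+tq)$ exists for every $q\neq0$.
\end{enumerate}
\end{assumption}

Both conditions hold if $P$ is smooth in polar coordinates around $K_j$, up to radius zero. We call $P_j$ the \textbf{tangent model} at $K_j$. It is homogeneous of degree zero and, by (i), smooth away from $q=0$. The convergence in (ii) is uniform for $|q|=1$, so $P_j$ is constant exactly when $P$ extends continuously to $K_j$. We also write $P_j$ for the corresponding Fourier multiplier on $L^2(\R^2;\C^N)$.

\subsection{Graphene and the canonical models}\label{sec:graphene}

Let $\theta_q$ be the polar angle of $q$. Up to a constant unitary matrix, the canonical model of \cite{MP} with vorticity of absolute value $n$ is
\begin{equation}\label{canonical}
\Pi_n(q)=\frac12\begin{pmatrix}1&-\eu^{-\iu n\theta_q}\\-\eu^{\iu n\theta_q}&1\end{pmatrix}.
\end{equation}
A rotation of $q$, or a change of the sign of $n$, conjugates $\Pi_n$ by a constant unitary matrix.

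The nearest-neighbour model of $n$ rhombohedrally stacked graphene layers \cite{MM} has the Bloch Hamiltonian
\[
\begin{pmatrix}0&A(k)^*\\A(k)&0\end{pmatrix},\qquad A(k)=\gamma(k)+t_\perp S .
\]
Here $t_\perp>0$, $S$ is the nilpotent shift on $\C^n$, and $\gamma$ is the structure factor of the honeycomb lattice. It vanishes at the two Dirac points only, where its differential is a similarity of the plane. The cases $n=1,2$ are monolayer and Bernal bilayer graphene.

The projector $P$ on the negative bands satisfies Assumption \ref{Ass}. Indeed, it is an affine function of the unitary polar factor $U$ of $A$ and of its adjoint. Write $\gamma=|\gamma|\eu^{\iu\phi}$, and let $V_\phi$ be a diagonal unitary matrix, smooth in $\phi$, with $V_\phi SV_\phi^{-1}=\eu^{-\iu\phi}S$. Then $U(\gamma)=\eu^{\iu\phi}V_\phi U(|\gamma|)V_\phi^{-1}$. By Rellich's theorem \cite[Ch.~II]{Kato}, $U(|\gamma|)$ extends analytically to $|\gamma|=0$. Its value there is a real unitary extension of $S$, hence equals $S\pm(S^*)^{n-1}$. Thus $U(\gamma)$ approaches $S\pm\eu^{\iu n\phi}(S^*)^{n-1}$. \emph{Both tangent models are therefore unitarily equivalent to the direct sum of $\Pi_n$ and a constant projector.}

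\subsection{Entanglement entropies}

For $E\subset\R^2$, let $T_E=1_EP1_E$, where $1_E$ projects onto the sites of $E\cap\Gamma$. In the quasi-free state defined by $P$, the von Neumann and R\'enyi entropies of a bounded region $E$ are $\Tr h(T_E)$ and $\Tr h_\alpha(T_E)$ \cite{Pe}, where
\[
h(u)=-u\log u-(1-u)\log(1-u),\qquad h_\alpha(u)=\frac{\log\big(u^\alpha+(1-u)^\alpha\big)}{1-\alpha}.
\]
The variance of the particle number in $E$ is $\Tr\fv(T_E)$, with $\fv(u)=u(1-u)$.

\begin{df}[\textbf{Admissible functions}]
A continuous function $f\colon[0,1]\to\R$ is admissible if it is of class $C^7$ in $(0,1)$ and, for some $a\in(1/2,1)$,
\[
\|f\|_a:=\max_{0\le m\le7}\ \sup_{0<u<1}\big(u(1-u)\big)^{m-a}|f^{(m)}(u)|<\infty .
\]
\end{df}

The function $h$ is admissible, as are $h_\alpha$ for $\alpha>1/2$ and all smooth functions on $[0,1]$ vanishing at the endpoints. It will be important to express $f(T_E)$ through a commutator, because the latter lives near the boundary of $E$.

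\begin{lemma}\label{commutator}
Let $\|f\|_a<\infty$ and $0<\delta<2a-1$. There are complex measures $\mu_1,\mu_2$ on a fixed bounded subset of $\C\setminus\R$, with
\begin{equation}\label{measure}
\int|\operatorname{Im}z|^{-2-\delta}\,\di|\mu_i|(z)\le C\|f\|_a ,
\end{equation}
for which the following holds. The functions $F_i(t)=\int(t-z)^{-1}\di\mu_i(z)$ vanish at $t=0$, and for any two orthogonal projectors $\chi,P$ on a Hilbert space,
\begin{equation}\label{Z}
f(\chi P\chi)=\chi Z\chi,\qquad Z:=F_1(D)+\big(P-\tfrac12\big)F_2(D),\qquad D:=\iu[\chi,P].
\end{equation}
\end{lemma}

\begin{proof}
Write $f(u)=f_1(u)+(u-\frac12)f_2(u)$, with $f_i(u)=f_i(1-u)$. Define even functions $F_i$ on $[-\frac12,\frac12]$ by $F_i(t)=f_i(u)$ when $t^2=u(1-u)$. An even $C^6$ function is a $C^3$ function of the square of its argument \cite{Wh}, so $F_i$ is $C^3$ up to $t=\pm\frac12$. Hence $F_i$ extends to an even function supported in $[-1,1]$, with
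\[
|F_i^{(m)}(t)|\le C\|f\|_a|t|^{2a-m},\qquad m\le3 .
\]
The operator $D^2$ commutes with $\chi$, and equals $T(1-T)$ on its range, where $T=\chi P\chi$. This gives \eqref{Z}.

Split $F_i$ smoothly into pieces supported where $|t|\approx2^{-l}$, $l\ge0$. Apply to each piece the Helffer--Sj\"ostrand formula \cite[Ch.~2]{Da}, using the second-order almost analytic extension cut off at $|\operatorname{Im}z|\approx2^{-l}$. The resulting measure is supported in $|z|\le C2^{-l}$, and its density is at most $C\|f\|_a2^{l(3-2a)}|\operatorname{Im}z|^2$. Its contribution to \eqref{measure} is at most $C\|f\|_a2^{-l(2a-1-\delta)}$, which is summable.
\end{proof}

\section{Locality of the entropy density}\label{sec:local}

We call $E\subset\R^2$ \emph{polygonal} if its boundary is contained in finitely many lines. A \emph{cutoff} is a real function in $C_c^\infty(\R^2)$, and $\varphi\prec\eta$ means that $\eta=1$ near $\supp\varphi$.

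Fix a scale $R\ge1$. In this Section, a function $g$ on $\R^2$ acts on $\Hi$ as multiplication by $g(x/R)$. Let $\chi$ be the indicator function of a polygonal set $E$, let $D$ and $Z$ be as in \eqref{Z}, and put
\[
G=(D-z)^{-1},\qquad y=|\operatorname{Im}z| ,
\]
with $z$ in a fixed bounded subset of $\C\setminus\R$. Primes denote the same objects for a second polygonal set $E'$. \emph{Constants never depend on $R$, $z$ or $f$.}

We write $\|\cdot\|_r$ for the Schatten (quasi-)norms, $r>0$. Besides H\"older's inequality, we use the following facts \cite[Ch.~11]{BS}:
\[
\|X+Y\|_r^r\le\|X\|_r^r+\|Y\|_r^r\quad(r\le1),\qquad \|X\|_p^p\le\|X\|^{p-r}\|X\|_r^r\quad(r\le p).
\]

\subsection{Estimates on the Fermi projector}

Choose $\lambda_0>0$ so that the discs of radius $4\lambda_0$ around the $K_j$ are disjoint and embedded in $\T^*$. Let $\sigma$ be a cutoff equal to $1$ for $|q|\le1$ and to $0$ for $|q|\ge2$. Define the Fourier multiplier $\sigma_\lambda(k)=\sum_j\sigma((k-K_j)/\lambda)$.

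\begin{lemma}\label{Schatten}
Let $\eta$ be a cutoff.
\begin{enumerate}[(i)]
\item $\|[\eta,P(1-\sigma_{s/R})]\|\le C/s$ for $\lambda_0\le s\le\lambda_0R$.
\item $\|[\eta,D]\|_p\le C$ for every $p>1$.
\item If $g$ is bounded and $\dist(\supp g,\supp\eta)>0$, then $\|gP\eta\|_r\le C$ for every $r>0$.
\end{enumerate}
\end{lemma}

\begin{proof}
Decompose $P(1-\sigma_{s/R})=\sum_\lambda P^{(\lambda)}$, where $\lambda$ runs over the numbers $2^ms/R\le2\lambda_0$ with $m\ge1$. Here $P^{(\lambda)}=P(\sigma_\lambda-\sigma_{\lambda/2})$, except for the last piece, which is $P(1-\sigma_{\lambda/2})$. By Assumption \ref{Ass}(i), the kernel of each piece is a sum of a bounded number of terms
\[
\eu^{\iu K\cdot(x-x')}\lambda^2\kappa(\lambda(x-x')),
\]
with $\kappa$ in a bounded subset of the Schwartz space. For the last piece, one sees this by lifting its smooth symbol to $\R^2$ with a partition of unity. The multiplier $\sigma_\lambda$ has a kernel of the same form.

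Tile the plane by squares $Q$ of side $1/\lambda$. Consider a kernel $\lambda^2w(\lambda x,\lambda x')$ on $Q\times Q'$, with $w$ smooth. Cut $w$ off outside the doubled squares and expand it in a Fourier series. Each Fourier mode gives an operator of bounded rank and norm, because $Q$ contains $O(\lambda^{-2})$ sites. So the $r$-quasi-norm is controlled by finitely many derivatives of $w$. Since $\lambda R\ge\lambda_0$, we obtain for all $r>0$ and $n\in\N$
\begin{align}
\|1_QP^{(\lambda)}1_{Q'}\|_r&\le C\,(1+\lambda\dist(Q,Q'))^{-n},\label{block1}\\
\|1_Q[\eta,P^{(\lambda)}]1_{Q'}\|_r&\le C\,(\lambda R)^{-1}(1+\lambda\dist(Q,Q'))^{-n}.\label{block2}
\end{align}
The Schur test and \eqref{block2} give $\|[\eta,P^{(\lambda)}]\|\le C(\lambda R)^{-1}$, and (i) follows.

For (ii) and (iii), take $s=\lambda_0$. The bound \eqref{block1} also holds for $\sigma_{2s/R}$, with $\lambda=2s/R$, and only $O(1)$ of the corresponding squares meet $R\supp\eta$. Hence $\|\eta\sigma_{2s/R}\|_r\le C$. Since $\sigma_{2s/R}\sigma_{s/R}=\sigma_{s/R}$, both $\eta P\sigma_{s/R}$ and its adjoint are bounded in every Schatten quasi-norm. It remains to treat the pieces $P^{(\lambda)}$.

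We have $[\eta,D]=\iu[\chi,[\eta,P]]$. The $(Q,Q')$ block of $[\chi,[\eta,P^{(\lambda)}]]$ vanishes unless one of the two squares, say $Q$, meets $R\supp\eta$, and $\chi$ is not constant on $Q\cup Q'$. In that case
\[
\lambda\dist(Q,R\,\partial E)\le C(1+\lambda\dist(Q,Q')).
\]
As $\partial E$ lies in finitely many lines, the sum of $(1+\lambda\dist(Q,R\,\partial E))^{-2}$ over the squares meeting $R\supp\eta$ is $O(\lambda R)$. By \eqref{block2}, the trace norm of $[\chi,[\eta,P^{(\lambda)}]]$ is therefore $O(1)$. Its operator norm is $O((\lambda R)^{-1})$, so its $p$-norm is $O((\lambda R)^{-1+1/p})$. Summing over $\lambda$ proves (ii).

In (iii) we may assume $r\le1$. There are $O((\lambda R)^2)$ squares $Q'$ meeting $R\supp\eta$, and the relevant pairs satisfy $\lambda\dist(Q,Q')\ge c\lambda R-3$. With $n$ large, \eqref{block1} gives $\|gP^{(\lambda)}\eta\|_r^r\le C(\lambda R)^{-1}$, which is again summable.
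\end{proof}

\subsection{Comparison of two regions}

\begin{prop}[\textbf{Uniform locality}]\label{locality}
Let $f$ be admissible and $\varphi$ a cutoff.
\begin{enumerate}[(i)]
\item Suppose that $E$ and $E'$ agree in a neighbourhood of $\supp\varphi$. Then, for all $p>1$, $m\ge1$ and $\delta>0$,
\begin{equation}\label{resdiff}
\|(G-G')\varphi\|_{p/m}\le Cy^{-m-2},\qquad \|(G-G')\varphi\|_1\le Cy^{-2-\delta}.
\end{equation}
Consequently $\|(Z-Z')\varphi\|_1\le C\|f\|_a$.
\item Suppose that $\R^2\setminus E$ is bounded and that $\varphi=1$ near its closure. Then $\|Z(1-\varphi)\|_1\le C\|f\|_a$.
\end{enumerate}
\end{prop}

\begin{proof}
We first show, by induction on $m$, that for all cutoffs $\varphi\prec\eta$
\begin{equation}\label{offdiag}
\|(1-\eta)G\varphi\|_{p/m}\le Cy^{-m-1}.
\end{equation}
Choose $\varphi\prec\eta_2\prec\eta_1\prec\eta$. Then
\begin{equation}\label{identity1}
(1-\eta)G\varphi=(1-\eta)[G,\eta_1]\varphi=(1-\eta)G[\eta_1,D]G\varphi .
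\end{equation}
The case $m=1$ follows from Lemma \ref{Schatten}(ii). For $m>1$, write
\[
[\eta_1,D]G\varphi=[\eta_1,D](1-\eta_2)G\varphi-(1-\eta_1)D\eta_2G\varphi .
\]
By H\"older's inequality and the inductive hypothesis, the first term is $O(y^{-m})$ in the $p/m$-quasi-norm. The second is $O(y^{-1})$ in every quasi-norm, by Lemma \ref{Schatten}(iii). This proves \eqref{offdiag}.

For (i), choose $\eta\succ\varphi$ supported in an open set where $E$ and $E'$ agree. Then $(\chi-\chi')\eta=0$, and the resolvent identity gives
\begin{equation}\label{identity2}
(G-G')\varphi=-\iu G(\chi-\chi')P\eta G'\varphi-G(D-D')(1-\eta)G'\varphi .
\end{equation}
Lemma \ref{Schatten}(iii) and \eqref{offdiag} yield the first bound in \eqref{resdiff}. Now take $r=p/m<1$ and interpolate with $\|G-G'\|\le2/y$:
\[
\|(G-G')\varphi\|_1\le Cy^{-(1-r)}y^{-(m+2)r}=Cy^{-1-p(m+1)/m}.
\]
For $p$ close to $1$ and $m$ large, this is the second bound. The estimate on $Z-Z'$ follows from \eqref{measure}.

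For (ii), the operator $D(1-\varphi)=-\iu(1-\chi)P(1-\varphi)$ has bounded trace norm, by Lemma \ref{Schatten}(iii) applied to its adjoint. Hence $(G+z^{-1})(1-\varphi)=z^{-1}GD(1-\varphi)$ has trace norm $O(y^{-2})$. Integrate against $\mu_i$ and use $F_i(0)=0$.
\end{proof}

Define the \textbf{density} $\rho_E(x):=\Tr_{\C^N}f(T_E)(x,x)$, which vanishes outside $E$, and its weighted sum at scale $R$,
\[
\cT_R(\varphi;E):=\sum_{x\in\Gamma}\varphi(x/R)\,\rho_{RE}(x).
\]
In the situation of Proposition \ref{locality}(i), we have $\chi\varphi=\chi'\varphi$, and therefore
\begin{equation}\label{traceformula}
\cT_R(\varphi;E)-\cT_R(\varphi;E')=\Tr\big(\chi(Z-Z')\varphi\big).
\end{equation}
For $E'=\R^2$ one has $D'=Z'=0$. The trace norm dominates the sum of the absolute values of the diagonal entries. So, if $\varphi$ is supported in the interior of $E$,
\begin{equation}\label{absolute}
\sum_{x\in\Gamma}|\varphi(x/R)\rho_{RE}(x)|\le C\|f\|_a .
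\end{equation}

\section{Universality of the tangent models}\label{sec:universality}

Let $Z_E^j$ be the operator \eqref{Z} on $L^2(\R^2;\C^N)$ built from the projectors $1_E$ and $P_j$. The next result says that the differences \eqref{traceformula} lose all memory of the lattice at large scales.

\begin{theorem}\label{Th:universality}
Let $f$, $E$, $E'$ and $\varphi$ be as in Proposition \ref{locality}(i). Then each operator $(Z^j_E-Z^j_{E'})\varphi$ has trace norm at most $C\|f\|_a$, and
\[
\lim_{R\to\infty}\big(\cT_R(\varphi;E)-\cT_R(\varphi;E')\big)=\sum_{j=1}^M\Tr\big(1_E(Z^j_E-Z^j_{E'})\varphi\big).
\]
\end{theorem}

\subsection{Blow-up at the intersection points}

We now indicate the dependence on $R$ by a subscript. Let $\Hi_\infty=\bigoplus_jL^2(\R^2;\C^N)$ and $\cP=\bigoplus_jP_j$. Define $J_R\colon\Hi_\infty\to\Hi$ by
\[
(J_R\xi)(x)=\frac1R\sum_{j=1}^M\eu^{\iu K_j\cdot x}\,\xi_j^{R}(x/R),
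\]
where $\xi^R_j$ is obtained from $\xi_j$ by restricting its Fourier transform to $|q|<\lambda_0R$. By Plancherel's theorem, $J_R$ is a partial isometry and $J_R^*J_R\to1$ strongly.

For uniformly bounded operators $X_R$ on $\Hi$ and an operator $X$ on $\Hi_\infty$, we write
\begin{itemize}
\item $X_R\to X$ if $\|X_RJ_R\xi-J_RX\xi\|\to0$ for every $\xi$;
\item $X_R\Rightarrow X$ if $X$ is compact and $\|X_R-J_RXJ_R^*\|\to0$.
\end{itemize}
The first notion is preserved by sums, by products, and by taking resolvents of self-adjoint operators at non-real points. If $X_R\Rightarrow X$, $Y_R\to Y$ and $Y_R^*\to Y^*$, then $Y_RX_R\Rightarrow YX$ and $X_RY_R\Rightarrow XY$. This is because strong convergence is uniform on compact sets.

\begin{lemma}\label{blowup}
One has $P\to\cP$, and $g_R\to g$ for every bounded function $g$ that is continuous almost everywhere. For every cutoff $\eta$, one has $[\eta_R,P]\Rightarrow[\eta,\cP]$.
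\end{lemma}

\begin{proof}
The operator $PJ_R$ is $J_R$ composed with the multipliers $P(K_j+q/R)$. So the first claim follows from Assumption \ref{Ass}(ii) and dominated convergence.

If $\xi$ and $\xi'$ have Fourier transforms in $C_c^\infty$, convergence of Riemann sums gives
\[
\limsup_{R\to\infty}\|g_RJ_R\xi-J_R\xi'\|\le\sum_j\|g\xi_j-\xi_j'\|_{L^2}.
\]
Let $\xi'$ approach $g\xi$. The second claim follows by density.

Fix $s\ge\lambda_0$, and set $X_R=\eta_RP\sigma_{s/R}$ and $X=\eta\cP\sigma(\cdot/s)$. As above, $X_R\to X$. Moreover,
\[
\|X_R\|_2^2=\sum_{x\in\Gamma}\eta(x/R)^2\int_{\T^*}\|P(k)\sigma_{s/R}(k)\|_2^2\,\frac{\di k}{(2\pi)^2}\longrightarrow\|X\|_2^2 .
\]
The operators $J_R^*X_RJ_R$ are bounded in Hilbert--Schmidt norm and converge strongly to $X$. Hence they converge weakly in the Hilbert--Schmidt class. Expanding the square shows that $\|X_R-J_RXJ_R^*\|_2\to0$. Subtracting the adjoint, we get
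\[
[\eta_R,P\sigma_{s/R}]\Rightarrow[\eta,\cP\sigma(\cdot/s)] .
\]
The rest of the commutator has norm at most $C/s$ by Lemma \ref{Schatten}(i), and so does its limit in the sense of $\to$. Let $s\to\infty$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{Th:universality}]
Fix $z$. Let $X_R=(G_R-G_R')\varphi_R$, and let $X$ be the same expression on $\Hi_\infty$. In \eqref{identity2}, replace $(\chi-\chi')P\eta$ by the equal operator $(\chi-\chi')[P,\eta]$, and insert \eqref{identity1} in the second term. Recall that $[\eta_1,D']=\iu[\chi',[\eta_1,P]]$. Each resulting term contains a commutator of $P$ with a cutoff, and all its other factors converge together with their adjoints. The same identities hold on $\Hi_\infty$, so Lemma \ref{blowup} gives $X_R\Rightarrow X$.

In particular $J_R^*X_RJ_R$ converges to $X$ in norm, and $X$ inherits the bounds \eqref{resdiff}. With $r=p/m<1$ we conclude that
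\[
\|X_R-J_RXJ_R^*\|_1\le\|X_R-J_RXJ_R^*\|^{1-r}\,\|X_R-J_RXJ_R^*\|_r^r\longrightarrow0 .
\]
Hence $\Tr(Y_RX_R)\to\Tr(YX)$ whenever $Y_R\to Y$. Apply this to $Y_R=\chi_R$ and to $Y_R=\chi_R(P-\frac12)$, and integrate against $\mu_1$ and $\mu_2$ respectively. Dominated convergence applies by \eqref{measure} and \eqref{resdiff}. The claim follows from \eqref{traceformula}.
\end{proof}

\subsection{The corner coefficient}

If $X$ is a trace class operator on $L^2(\R^2;\C^N)$, the functional $g\mapsto\Tr(Xg)$ on bounded functions is given by an integrable density. Taking $E'=\R^2$ in Theorem \ref{Th:universality}, we obtain a locally integrable function $\rho^j_E$ on the interior of $E$ such that
\[
\Tr\big(f(1_EP_j1_E)\varphi\big)=\int\varphi\,\rho^j_E
\]
for all cutoffs $\varphi$ supported there. We set $\rho^j_E=0$ elsewhere. For a general $E'$, the Theorem says that $\varphi(\rho^j_E-\rho^j_{E'})$ is integrable \emph{up to the boundary}, and that
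\begin{equation}\label{limit}
\lim_{R\to\infty}\big(\cT_R(\varphi;E)-\cT_R(\varphi;E')\big)=\sum_j\int_{\R^2}\varphi\,(\rho^j_E-\rho^j_{E'}).
\end{equation}

The operator $P_j$ commutes with translations and dilations. For a half-plane $H$, this forces
\[
\rho^j_H(x)=c^j_H\,\dist(x,\partial H)^{-2}\qquad(x\in H)
\]
with a constant $c_H^j$. A \emph{wedge} $W=[\theta_-,\theta_+]$ is the set of points whose polar angle lies in that interval, where $0<\theta_+-\theta_-<2\pi$. For a wedge, the same argument gives $\rho^j_W(x)=|x|^{-2}\rho^j_W(\theta_x)$. Let $H_\pm$ be the half-planes that agree with $W$ near its two edges.

\begin{df}[\textbf{Corner coefficient}]\label{Def:corner}
The corner coefficient of the wedge $W$ in the model $P_j$ is
\[
b_f(W;P_j):=\lim_{\epsilon\downarrow0}\left(\int_{\theta_-+\epsilon}^{\theta_+-\epsilon}\rho^j_W(\theta)\,\di\theta-\big(c^j_{H_-}+c^j_{H_+}\big)\cot\epsilon\right).
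\]
\end{df}

The limit exists, because $\rho^j_W-\rho^j_{H_\pm}$ is integrable near the corresponding edge. It depends only on $f$, $W$ and $P_j$. It is linear in $f$, and the trace norm bound of Theorem \ref{Th:universality} gives $|b_f|\le C\|f\|_a$. It vanishes if $W$ is a half-plane or if $P_j$ is constant.

For the canonical model \eqref{canonical}, rotation covariance shows that $b_h(W;\Pi_n)$ depends only on the opening angle $\theta$ of $W$. We denote it by $-a_n(\theta)$.

\begin{rmk}[\textbf{Mutual information}]
Let $\Omega_1$ and $\Omega_2$ be disjoint closed polygons. Apply \eqref{limit} with $E=\Omega_i$, $E'=\Omega_1\cup\Omega_2$, and a cutoff equal to $1$ on $\Omega_i$ and supported away from the other polygon. It follows that the mutual information of $R\Omega_1$ and $R\Omega_2$ converges as $R\to\infty$. The limit is a sum of finite contributions, one from each tangent model.
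\end{rmk}

\section{Entanglement entropy of polygons}\label{sec:entropy}

A \emph{lattice polygon} is a closed simple polygon with vertices in $\Gamma$. Let $E$ be a lattice polygon or the complement of one. Near a vertex $v$, it agrees with $v+W_v$ for a wedge $W_v$. Near the interior of an edge $e$, it agrees with a closed or open half-plane $H_e$. We set
\[
B_f(E):=\sum_v\sum_{j=1}^Mb_f(W_v;P_j).
\]
The main results of the paper are the following two Theorems.

\begin{theorem}\label{Th:main}
Let $P$ satisfy Assumption \ref{Ass} and let $f$ be admissible. Let $E$ be a lattice polygon or the complement of one. Then, as $L\to\infty$ through the integers,
\[
\Tr f(T_{LE})=L\sum_e\tau_{H_e}|e|+B_f(E)\log L+o(\log L),
\]
where the constants $\tau_H$ are defined in \eqref{tension}.
\end{theorem}

\begin{theorem}\label{Th:sign}
Let $P$ satisfy Assumption \ref{Ass} and let $\Omega$ be a lattice polygon. If at least one tangent model is not constant, then $B_h(\Omega)<0$. Otherwise $B_h(\Omega)=0$.
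\end{theorem}

The proofs are given in Subsections \ref{sec:proofmain} and \ref{sec:proofsign}. Together with Subsection \ref{sec:graphene}, these Theorems immediately give the result for graphene.

\begin{crl}
Consider the ground state of spinless $n$-layer rhombohedral graphene at half filling, $n\ge1$. Let $\Omega$ be a lattice polygon with interior angles $\theta_v$. The von Neumann entropy of $L\Omega$ satisfies
\[
S(L\Omega)=\mathrm{const}\cdot L-2\sum_va_n(\theta_v)\,\log L+o(\log L),\qquad\sum_va_n(\theta_v)>0 .
\]
The function $a_n$ depends only on the vorticity $n$. In particular, it does not depend on $t_\perp$, or on whether the edges are of zigzag, armchair or any other type.
\end{crl}

\subsection{Reduction to a local problem around the corners}

Let $H$ be a closed or open half-plane whose boundary contains a point of $\Gamma$ and is parallel to a primitive vector $w\in\Gamma$. Let $x_\parallel$ be the coordinate along $\partial H$, and $x_\perp$ the distance from it. The density $\rho_H$ is bounded and $w$-periodic.

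By \eqref{absolute}, the sum of $|\rho_H|$ over $\{|x_\parallel|\le t,\ t\le x_\perp\le2t\}$ is bounded uniformly in $t\ge1$. By periodicity, the sum over one period of this strip is $O(1/t)$. Adding dyadic strips, we obtain
\begin{equation}\label{tail}
\sum_{0\le x_\parallel<|w|,\ x_\perp\ge t}|\rho_H(x)|\le C\|f\|_a/t .
\end{equation}
We can therefore define the entropy per unit length,
\begin{equation}\label{tension}
\tau_H:=\frac1{|w|}\sum_{0\le x_\parallel<|w|}\rho_H(x).
\end{equation}

Call a cutoff $\varphi$ \emph{adapted} to $E$ if it vanishes near the vertices and, near each edge, depends only on the coordinate along that edge. For an edge $e$, let $g_e(x)$ be the value of $\varphi$ at the orthogonal projection of $x$ on $\partial H_e$ if this projection lies in $e$, and zero otherwise.

\begin{prop}\label{adapted}
Let $E$ be as in Theorem \ref{Th:main}, with $R\in\N$. Alternatively, let $E$ be a wedge with edges parallel to lattice vectors, with $R$ real. If $\varphi$ is adapted to $E$, then
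\[
\lim_{R\to\infty}\Big(\cT_R(\varphi;E)-R\sum_e\tau_{H_e}\int_e\varphi\Big)=\sum_j\int_{\R^2}\Big(\varphi\rho^j_E-\sum_eg_e\rho^j_{H_e}\Big),
\]
and the integrals converge absolutely.
\end{prop}

\begin{proof}
Write $\varphi=\varphi_0+\sum_e\varphi_e$. Here $\varphi_0$ vanishes near $\partial E$, while $\varphi_e$ is supported where $E$ agrees with $H_e$ and equals $g_e$ near $\partial H_e$. Formula \eqref{limit} with $E'=\R^2$ applies to $\varphi_01_E$. With $E'=H_e$, it applies to the difference $\cT_R(\varphi_e;E)-\cT_R(\varphi_e;H_e)$. It remains to study
\[
\cT_R(\varphi_e;H_e)=\cT_R(g_e;H_e)+\cT_R(\varphi_e-g_e;H_e).
\]
In both cases of the statement, $RH_e$ is a lattice translate of $H_e$.

In the first term, sum along the orbits of the translation by $w$. The Riemann sums of the smooth function $g_e$ have error $O(1/R)$, and $\rho_{H_e}$ is absolutely summable over a period. This term is therefore $R\tau_{H_e}\int_e\varphi+O(1/R)$.

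In the second term, $\varphi_e-g_e$ vanishes near $\partial H_e$, and its support is bounded in $x_\parallel$. Cut it off smoothly at $x_\perp\approx t$. By \eqref{tail}, the discarded part contributes $O(1/t)$, uniformly in $R$. Formula \eqref{limit} applies to the rest. Letting $t\to\infty$, we see that the second term converges to $\sum_j\int(\varphi_e-g_e)\rho^j_{H_e}$. Adding all contributions proves the claim.
\end{proof}

\subsection{Proof of Theorem \ref{Th:main}}\label{sec:proofmain}

For each corner $W=W_v$, choose a function $|x|_W$ that is positive and smooth for $x\ne0$ and homogeneous of degree one. We require it to equal the coordinate along each edge of $W$ in a conical neighbourhood of that edge. Let $\Psi$ be a smooth function on $[0,\infty)$, equal to $1$ near $0$ and with small support. Put $\varphi_v(x)=\Psi(|x-v|_{W_v})$.

\emph{Step 1: away from the corners.} Let $\varphi_\infty$ be a cutoff equal to $1$ near the polygon and near the supports of the $\varphi_v$. Then
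\[
1=\sum_v\varphi_v+\varphi_*+(1-\varphi_\infty),
\]
where $\varphi_*$ is adapted to $E$. The last summand contributes nothing to $\Tr f(T_{LE})$ if $E$ is bounded. Otherwise it contributes $O(1)$, by Proposition \ref{locality}(ii). Apply Proposition \ref{adapted} to $\varphi_*$, and Proposition \ref{locality}(i) to each $\varphi_v$ with $E'=v+W_v$. Since $Lv\in\Gamma$, we get
\begin{equation}\label{split}
\Tr f(T_{LE})=L\sum_e\tau_{H_e}\int_e\varphi_*+\sum_v\cT_L\big(\Psi(|\cdot|_{W_v});W_v\big)+O(1).
\end{equation}

\emph{Step 2: one scale at one corner.} Let $\psi(t)=-t\Psi'(t)$, so that
\[
\int_0^\infty\psi(t)\,\di t=\int_0^\infty\Psi(t)\,\di t,\qquad\int_0^\infty\psi(t)\,\frac{\di t}t=1 .
\]
The cutoff $\psi(|\cdot|_W)$ is adapted to $W$. To evaluate the limit in Proposition \ref{adapted}, remove from the plane the sectors of half-angle $\epsilon$ around the two edges, and let $\epsilon\downarrow0$. By homogeneity, the term containing $\rho^j_W$ gives $\int_{\theta_-+\epsilon}^{\theta_+-\epsilon}\rho^j_W(\theta)\,\di\theta$. The term of the edge $\pm$ gives
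\[
\int_0^\infty\psi(t)\int_{t\tan\epsilon}^\infty\frac{c^j_{H_\pm}}{x_\perp^2}\,\di x_\perp\,\di t+o(1)=c^j_{H_\pm}\cot\epsilon+o(1),
\]
where the $o(1)$ accounts for the sector removed around the other edge. By Definition \ref{Def:corner}, as $R\to\infty$,
\begin{equation}\label{onescale}
\cT_R\big(\psi(|\cdot|_W);W\big)=R\,(\tau_{H_-}+\tau_{H_+})\int_0^\infty\Psi+\sum_jb_f(W;P_j)+o(1).
\end{equation}

\emph{Step 3: sum over the scales.} We have $RW=W$ and $R\,\partial_R\Psi(t/R)=\psi(t/R)$. Therefore
\begin{align*}
\cT_L\big(\Psi(|\cdot|_W);W\big)&=O(1)+\int_1^L\cT_R\big(\psi(|\cdot|_W);W\big)\,\frac{\di R}R\\
&=L\,(\tau_{H_-}+\tau_{H_+})\int_0^\infty\Psi+\sum_jb_f(W;P_j)\log L+o(\log L),
\end{align*}
by \eqref{onescale}. Insert this in \eqref{split}, and note that $\int_e\varphi_*+2\int_0^\infty\Psi=|e|$. \qed

\subsection{Proof of Theorem \ref{Th:sign}}\label{sec:proofsign}

If all the $P_j$ are constant, all corner coefficients vanish. We assume from now on that one of them is not. The use of strong subadditivity to constrain corner terms goes back to \cite{HT}. Here we must also allow anisotropic models and obtain a strict inequality.

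\emph{Step 1: submodular functions.} Call an admissible function $f$ \emph{submodular} if
\begin{equation}\label{submodular}
\Tr f(T_A)+\Tr f(T_{A'})-\Tr f(T_{A\cap A'})-\Tr f(T_{A\cup A'})\ge0
\end{equation}
for all finite $A,A'\subset\Gamma$. For $s>0$, let
\[
\ell_s(u)=\log(u+s)+\log(1-u+s)-\log\big(s(1+s)\big).
\]
Koteljanskii's inequality \cite[Sec.~7.8]{HJ} states that the principal minors of a positive definite matrix satisfy $\det_A\det_{A'}\ge\det_{A\cap A'}\det_{A\cup A'}$. Applied to $P+s$ and to $1-P+s$, it shows that $\ell_s$ is submodular.

Comparing second derivatives and boundary values gives $h=\int_0^\infty\ell_s\,\di s$. For $s_0>0$, put $h^>=\int_{s_0}^\infty\ell_s\,\di s$ and $h^<=h-h^>$. Then $h$ and $h^<$ are submodular. Since $(h^>)''(u)=-(u+s_0)^{-1}-(1-u+s_0)^{-1}$, we have
\begin{equation}\label{tovariance}
\|s_0h^>-\fv\|_a\longrightarrow0\qquad(s_0\to\infty).
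\end{equation}

\emph{Step 2: inequalities for corners.} Traverse the boundary of a region with the region on the left. At a vertex where the direction of motion turns from the angle $\omega$ to the angle $\omega'$, with $|\omega'-\omega|<\pi$, the corner is $[\omega',\omega+\pi]$. Set
\[
\beta_f(\omega,\omega')=\sum_jb_f\big([\omega',\omega+\pi];P_j\big),\qquad\text{so that }\beta_f(\omega,\omega)=0 .
\]
All directions below are those of lattice vectors.

Let $\omega_1<\omega_2$ and $\omega_1'<\omega_2'$, with $|\omega_i'-\omega_l|<\pi$ for all $i,l$. Consider the wedges $W_i=[\omega_i',\omega_i+\pi]$. Their intersection is $[\omega_2',\omega_1+\pi]$, and their union is $[\omega_1',\omega_2+\pi]$. Let $Q$ be a lattice parallelogram centred at $0$, dilated so that the edges of the wedges meet $\partial Q$ at lattice points. Put $A=LQ\cap W_1$ and $A'=LQ\cap W_2$.

Near every point other than $0$, the unordered pairs $\{A,A'\}$ and $\{A\cap A',A\cup A'\}$ coincide. When we apply Theorem \ref{Th:main} to these four polygons, all edge terms cancel, as do all corners other than the origin. The left-hand side of \eqref{submodular} thus equals
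\begin{equation}\label{defect}
\big(\beta_f(\omega_1,\omega_1')+\beta_f(\omega_2,\omega_2')-\beta_f(\omega_1,\omega_2')-\beta_f(\omega_2,\omega_1')\big)\log L+o(\log L).
\end{equation}
For submodular $f$ the bracket is non-negative. Take $(\omega_1,\omega_2;\omega_1',\omega_2')$ equal to $(\omega,\omega';\omega',\omega'')$, to $(\omega',\omega'';\omega,\omega')$ and to $(\omega,\omega';\omega,\omega')$. For $\omega<\omega'<\omega''<\omega+\pi$ we obtain
\begin{gather}
\beta_f(\omega,\omega'')\le\beta_f(\omega,\omega')+\beta_f(\omega',\omega''),\qquad\beta_f(\omega'',\omega)\le\beta_f(\omega'',\omega')+\beta_f(\omega',\omega),\label{refine}\\
\Delta_f(\omega,\omega'):=\beta_f(\omega,\omega')+\beta_f(\omega',\omega)\le0 .\label{Delta}
\end{gather}

\emph{Step 3: closing the polygon.} Let $\vartheta_0<\dots<\vartheta_m=\vartheta_0+2\pi$ list the directions of the edges of $\Omega$ together with their opposites. By \eqref{refine}, splitting each turn of $\partial\Omega$ into steps between consecutive $\vartheta_i$ can only increase the sum of the $\beta_h$. The total turning angle is $2\pi$, so each step is taken once more forwards than backwards. By \eqref{Delta},
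\[
B_h(\Omega)\le\sum_{i=1}^m\beta_h(\vartheta_{i-1},\vartheta_i)=B_h(\Sigma).
\]
Here $\Sigma$ is a centrally symmetric convex lattice polygon with edge directions $\vartheta_i$, obtained as a Minkowski sum of lattice segments. Its complement has $B_h(\Sigma^c)=\sum_i\beta_h(\vartheta_i,\vartheta_{i-1})$.

For a bounded set $E$, let $Y=1_EP1_{E^c}$. Then $T_E(1-T_E)=YY^*$ and $T_{E^c}(1-T_{E^c})=Y^*Y$ have the same non-zero eigenvalues. Since $h$ is a function of $u(1-u)$, the sets $L\Sigma$ and $L\Sigma^c$ have equal entropies. Theorem \ref{Th:main} gives $B_h(\Sigma)=B_h(\Sigma^c)$, and hence
\begin{equation}\label{reduction}
B_h(\Omega)\le\frac12\sum_{i=1}^m\Delta_h(\vartheta_{i-1},\vartheta_i).
\end{equation}
By \eqref{Delta}, it suffices to show that one summand is strictly negative.

\emph{Step 4: strictness.} Let $P_j$ be non-constant. Away from the origin, its convolution kernel $\kappa_j$ is smooth and homogeneous. It does not vanish identically there, since otherwise $P_j(q)$ would be a bounded polynomial. So $\kappa_j$ is non-zero somewhere in the interior of one of the sectors $V=[\vartheta_{i-1},\vartheta_i]$. Let $V_1$ be the part of the interior of $V$ where $1\le|x|<2$. Then $1_{V_1}P_j1_{-V_1}\ne0$. By Lemma \ref{blowup} and lower semicontinuity of the Hilbert--Schmidt norm,
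\begin{equation}\label{lower}
\liminf_{R\to\infty}\|1_{RV_1}P1_{-RV_1}\|_2^2>0 .
\end{equation}

Take $\omega_1=\omega_1'=\vartheta_{i-1}$ and $\omega_2=\omega_2'=\vartheta_i$ in Step 2. Up to their edges, $A\setminus A'=LQ\cap V$ and $A'\setminus A=LQ\cap(-V)$. Since
\[
\Tr\fv(T_A)=\sum_{x\in A,\ x'\notin A}\|\check P(x-x')\|_2^2 ,
\]
the left-hand side of \eqref{submodular} for $\fv$ equals $2\|1_{A\setminus A'}P1_{A'\setminus A}\|_2^2$. Summing \eqref{lower} over dyadic values of $R$ shows that this is at least $c\log L$ for large $L$, with $c>0$. By \eqref{defect}, $\Delta_{\fv}(\vartheta_{i-1},\vartheta_i)<0$.

The corner coefficients are continuous in $f$. So \eqref{tovariance} gives $\Delta_{h^>}(\vartheta_{i-1},\vartheta_i)<0$ for $s_0$ large. Finally, $\Delta_{h^<}\le0$ by \eqref{Delta}, whence $\Delta_h(\vartheta_{i-1},\vartheta_i)<0$. With \eqref{reduction}, this completes the proof. \qed

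\appendix

\section{Charge fluctuations in the canonical models}

As a check on Definition \ref{Def:corner}, we evaluate it for $f=\fv$ and recover the known angular dependence of the charge fluctuations \cite{HLM,ESW}.

Away from the origin, the multiplier $\eu^{\iu n\theta_q}$ has a kernel of modulus $|n|/(2\pi|x|^2)$. The kernel of $\Pi_n$ therefore has squared Hilbert--Schmidt norm $c|x|^{-4}$, with $c=n^2/(8\pi^2)$. The density in this model is
\[
\rho_E(x)=c\int_{E^c}|x-x'|^{-4}\,\di x' ,
\]
so that $c_H=\pi c/4$. Let $W=H_-\cap H_+$ have angle $\theta<\pi$. For $x\in W$, inclusion--exclusion gives
\[
\rho_W(x)=\rho_{H_-}(x)+\rho_{H_+}(x)-c\int_W|x+x'|^{-4}\,\di x' .
\]
Each of the first two terms contributes $-(\pi c/4)\cot\theta$ to the corner coefficient.

The measure $|x+x'|^{-4}\di x\,\di x'$ on $W\times W$ is dilation invariant. It thus gives the same mass to $\{1\le|x|<\eu\}$ and to $\{1\le|x+x'|<\eu\}$. The last term consequently contributes
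\[
-c\int_0^\theta\frac{\sin\phi\,\sin(\theta-\phi)}{\sin\theta}\,\di\phi=-\frac c2\,(1-\theta\cot\theta).
\]
Altogether,
\[
b_{\fv}(W;\Pi_n)=-\frac{n^2}{16\pi^2}\,\big(1+(\pi-\theta)\cot\theta\big).
\]
In multilayer graphene, the corner term of the charge fluctuations therefore measures the square of the eigenspace vorticity.

\end{document}
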